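# Skein theory and Witten–Reshetikhin–Turaev invariants of links in hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any compact oriented hyperbolic 3-manifold with non-empty boundary, cusped or totally geodesic, and let $M$ be its double. We regard the Witten–Reshetikhin–Turaev invariant at $A=e^{\pi i/r}$ as a linear form on the Kauffman bracket skein module of $M$. We prove that its norm is at least $r^{-C}e^{r\operatorname{Vol}(X)/2\pi}$ for all large odd $r$. This is the growth rate predicted by the volume conjecture of Chen and Yang. There is a similar bound for links in a manifold with one cusp. When the skein module is spanned by links near the cusp, as it is for many two-bridge knots, we obtain the conjectured lower bound for the Turaev–Viro invariants themselves.

## §1 Introduction

Let $r\ge3$ be odd, and put $A=e^{\pi i/r}$ and $q=A^2$. For a framed link $J$ in a closed oriented 3-manifold $M$, let $w_r(M,J)$ be the $SO(3)$ Witten–Reshetikhin–Turaev invariant of [BHMV] at this root of unity. Our results concern absolute values, so the framing anomaly plays no role.

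Write $S(M)$ for the Kauffman bracket skein module over $\mathbb Q(A)$. Each skein class has a well defined invariant for all large $r$. As $S(M)$ is finite dimensional [GJS], finitely many links govern the behavior of all links in $M$.

Gilmer determined this behavior for the $SU(2)$ invariants in two cases. In a lens space they are given, after normalization, by finitely many Laurent polynomials evaluated at roots of unity [G2]. In a connected sum of copies of $S^1\times S^2$ they are given by rational functions [G1]. Such formulas bound the invariants, and all their Galois conjugates, by a power of $r$. We show that in the hyperbolic case the invariants grow exponentially, at a rate at least the volume.

Throughout, $X$ is a compact connected oriented 3-manifold with non-empty boundary. We assume that $X$ is *hyperbolic*: after its boundary tori are removed, it has a complete hyperbolic metric of finite volume in which the remaining boundary is totally geodesic. Let $M=DX$ be its double. The Turaev–Viro invariant $TV_r(X)$ equals $w_r(M,\emptyset)$, up to a factor bounded above and below by powers of $r$ [BP, DKY]. Chen and Yang [CY] conjectured that
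$$\lim_{r\to\infty}\frac{2\pi}{r}\log|TV_r(X)|=\operatorname{Vol}(X).\tag{1.1}$$

In §2, §3 and §4 we prove:

**Theorem 1.** *Let $J_1,\dots,J_d$ be links which span $S(M)$. There is a constant $C$ such that for all large odd $r$,*
$$\max_i|w_r(M,J_i)|\ \ge\ r^{-C}\exp\Big(\frac{r}{2\pi}\operatorname{Vol}(X)\Big).$$

If $\partial X$ contains no torus, then $M$ is a closed hyperbolic manifold of volume $2\operatorname{Vol}(X)$. So we have:

**Corollary 1.** *In this case there is a link $J\subset M$ with*
$$\limsup_{r\to\infty}\frac{4\pi}{r}\log|w_r(M,J)|\ge\operatorname{Vol}(M).$$
*The skein classes for which this fails form a proper subspace of $S(M)$.*

Theorem 1 also reduces one half of (1.1) to a statement in which the volume does not appear.

**Corollary 2.** *If $|w_r(M,J)|\le e^{o(r)}|w_r(M,\emptyset)|$ for each link $J$, then $\liminf\frac{2\pi}{r}\log|TV_r(X)|\ge\operatorname{Vol}(X)$.*

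The conjectures of [CY] are known for particular families. These include the complements of the figure-eight knot and the Borromean rings [DKY], integral surgeries on the figure-eight knot [O], and fundamental shadow link complements [BDKY]. They have recently been proved for long integral fillings of those complements [S], and for fillings of large volume [MWYY]. The work closest to ours is that of Yang [Y]. He colors the edges of an ideal triangulation and obtains the volume of a cone manifold, provided that the cone angles are small. Theorem 1 concerns the cone angle $2\pi$ and places no restriction on the hyperbolic manifold $X$.

Now suppose $\partial X$ is a single torus. Let $Y$ be a Dehn filling of $X$ with core $K$. For a link $J\subset X$ put
$$\|X,J\|_r^2=\sum_{a=0,2,\dots,r-3}|w_r(Y,K_a\cup J)|^2,$$
where $K_a$ is $K$ colored $a$. This is the squared norm of the TQFT vector of $(X,J)$, and $\|X,\emptyset\|_r^2=|w_r(M,\emptyset)|$. If $Y=S^3$, the terms are colored Jones polynomials at $e^{4\pi i/r}$, up to normalization. In §5 we prove:

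**Theorem 2.** *If $\partial X$ is a torus, there are finitely many links $J_i\subset X$ and a constant $C$ such that for all large odd $r$,*
$$\max_i\|X,J_i\|_r^2\ge r^{-C}\exp\Big(\frac r{2\pi}\operatorname{Vol}(X)\Big).$$

Skein theory sometimes allows us to remove the links. In §6 we prove:

**Theorem 3.** *Suppose $\partial X$ is a torus and $S(X)$ is spanned by links in a collar of $\partial X$. Then there is a constant $C$ such that for all large odd $r$,*
$$TV_r(X)\ge r^{-C}\exp\Big(\frac r{2\pi}\operatorname{Vol}(X)\Big).$$
*This applies to the exterior of every hyperbolic two-bridge knot whose non-abelian $SL_2(\mathbb C)$ characters form an irreducible curve.*

The hyperbolic double twist knots $J(k,l)$ with $k\ne l$ are examples [MPL].

We do not prove (1.1) itself. We give no upper bound. In Theorems 1 and 2 we cannot in general take the link to be empty, and we do not treat closed manifolds other than doubles.

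The difficulty in (1.1) is that the terms of the state sum are exponentially larger than their total. We do not estimate this cancellation. Instead we integrate the *reciprocal* of the summand over imaginary colors, and prove an exact bilinear identity between finitely many such integrals and the invariants of finitely many links. Convexity shows that the integrals are small. The identity then forces one of the invariants to be large.

The integrals are variants of the $6j$-symbols of the modular double [TV]. Their decay, and its relation to hyperideal tetrahedra, is due to Liu, Ming, Sun, Wu and Yang [LMSWY], following Andersen and Kashaev [AK] and Luo and Yang [LY]. In §2 we prove the inequality we need from that circle of ideas. Bilinear relations among state integrals and sums at roots of unity were found in examples by Garoufalidis and Kashaev [GK] and by Garoufalidis and Zagier [GZ].

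## §2 Proof of Theorem 1 (geometric part)

Let $\Lambda(u)=-\int_0^u\log(2\sin v)\,dv$ be the Lobachevsky function, continued holomorphically to $0<\operatorname{Re}u<\pi$ and continuously to the closed strip.

A *hyperideal tetrahedron* has its four vertices beyond infinity and is truncated along their polar planes. We use the following facts [BB, FP, LY].

- Hyperideal tetrahedra are parametrized by their dihedral angles $\vartheta_e>0$, subject to the condition that the three angles at each vertex have sum less than $\pi$.
- The six edge lengths $\ell_e$ are another system of coordinates, ranging over a connected open subset of $\mathbb R^6$.
- The function $\operatorname{cov}=\operatorname{Vol}+\frac12\sum\vartheta_e\ell_e$ satisfies $\partial\operatorname{cov}/\partial\ell_e=\vartheta_e/2$, by Schläfli's formula.
- As the edges of a regular hyperideal tetrahedron shrink to zero, its volume tends to $8\Lambda(\pi/4)$.

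**Lemma 1.** *$X$ has an ideal triangulation, with angles assigned to the edges of each tetrahedron, such that the angle sum around each edge is $2\pi$. The angles of each tetrahedron $\Delta$ are limits of those of hyperideal tetrahedra with limiting volume $v_\Delta$, and $\sum v_\Delta\ge\operatorname{Vol}(X)$.*

*Proof.* By [EP] and [K], $X$ decomposes into convex polyhedra with ideal or truncated vertices. We subdivide in the usual way [PW, FP]. Coning from a vertex divides each polyhedron into tetrahedra with ideal or truncated vertices. These are limits of hyperideal ones, and their volumes add up to $\operatorname{Vol}(X)$.

The two triangulations induced on a face differ by diagonal exchanges. For each exchange, insert a flat tetrahedron with angle $\pi$ on the two diagonals and angle $0$ elsewhere. These angles lie in the closure of the set of hyperideal angles, and the limiting volume is non-negative. ∎

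Number the edges of a tetrahedron so that its faces are $123$, $156$, $246$ and $345$. For $\ell\in\mathbb R^6$, let $\tau_1,\dots,\tau_4$ be the sums of the $\ell_e$ over these faces. Let $\eta_1,\eta_2,\eta_3$ be the sums over the quadrilaterals $1245$, $1346$ and $2356$, and put $\eta_0=0$. Since $\sum\tau_i=\sum\eta_j$, the equation
$$\prod_{i=1}^4(Z-e^{\tau_i})=\prod_{j=0}^3(Z+e^{\eta_j})\tag{2.1}$$
becomes, after division by $Z$, a real quadratic equation with non-zero leading and constant coefficients. Neither side of (2.1) vanishes at a root. For a root $Z$ of the quadratic put
$$\mu_1=-\frac{(Z+e^{\eta_1})(Z+e^{\eta_2})}{(Z-e^{\tau_1})(Z-e^{\tau_2})}=-\frac{(Z-e^{\tau_3})(Z-e^{\tau_4})}{(Z+1)(Z+e^{\eta_3})}.\tag{2.2}$$
Define $\mu_e$ for the other edges by symmetry.

**Lemma 2.** *Suppose the $|\ell_e|$ are the edge lengths of a hyperideal tetrahedron with angles $\vartheta_e$. Then (2.1) has a root with $\operatorname{Im}Z<0$. For this root, $\arg\mu_e=\operatorname{sgn}(\ell_e)\,\vartheta_e$.*

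*Proof.* Put $\mu=\mu_1$, $u=(1+\mu)Z$ and $v=e^{\eta_3}(\mu+e^{2\ell_4})/Z$. Clearing denominators in (2.2) gives
$$u+e^{2\ell_1}v=\mu(e^{\tau_1}+e^{\tau_2})-e^{\eta_1}-e^{\eta_2},\qquad u+v=e^{\tau_3}+e^{\tau_4}-\mu(1+e^{\eta_3}).\tag{2.3}$$
Solve for $u$ and $v$, and substitute into $uv=e^{\eta_3}(1+\mu)(\mu+e^{2\ell_4})$. We find that $\omega=e^{-\ell_4}\mu$ satisfies $\alpha_+\omega^2-2\beta\omega+\alpha_-=0$, where, with $c_i=\cosh\ell_i$,
$$\alpha_\pm=\big(c_1+\cosh(\ell_2\pm\ell_3)\big)\big(c_1+\cosh(\ell_5\pm\ell_6)\big),$$
$$\beta=c_2c_6+c_3c_5+c_1(c_2c_5+c_3c_6)-(c_1^2-1)c_4 .$$

The cosine law for hyperideal tetrahedra [LY] says that $\beta/\sqrt{\alpha_+\alpha_-}=\cos\vartheta_1$. So $\arg\mu=\pm\vartheta_1$. In particular $Z$ is not real, and one of the two roots has $\operatorname{Im}Z<0$.

Subtracting the equations (2.3) gives
$$Z=(e^{2\ell_1}-1)\,\frac{\mu+e^{2\ell_4}}{a\mu-b}$$
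with $a,b>0$. Hence $\operatorname{Im}Z$ and $\ell_1\operatorname{Im}\mu$ have opposite signs. ∎

For $0\le a\le\pi/2$ and $s\in\mathbb R$ put
$$h(a,s)=\operatorname{Re}\Lambda(a+is)=\Big(\frac\pi2-a\Big)|s|+\frac12\operatorname{Im}\operatorname{Li}_2\big(e^{2ia-2|s|}\big).$$
The last term lies between $0$ and $1$, and $h(\pi/2,s)=0$. For $0<a<\pi/2$ we have
$$h_s=\arg\sin(a+is),\qquad|h_s|<\frac\pi2-a,\qquad h_{ss}=-h_{aa}=\operatorname{Re}\cot(a+is)>0.\tag{2.4}$$

For $0\le\xi\le\pi/2$ and $y\in\mathbb R$ define
$$\Phi(\ell,\xi,y)=\sum_{i=1}^4h\Big(\xi,\frac{y-\tau_i}2\Big)+\sum_{j=0}^3h\Big(\frac\pi2-\xi,\frac{\eta_j-y}2\Big),\qquad\Psi(\ell)=\max_\xi\min_y\Phi(\ell,\xi,y).$$
The function $\Phi$ is convex in $(\ell,y)$ and concave in $\xi$. Thus $\Psi$ is convex. Writing $|\ell|=\sum|\ell_e|$, we have for some constant $c$
$$\Phi\ge\pi|y|-c|\ell|,\qquad0\le\Psi(\ell)\le c(1+|\ell|).\tag{2.5}$$

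**Lemma 3.** *For every hyperideal tetrahedron with angles $\vartheta_e$ and volume $v$, and every $\ell\in\mathbb R^6$,*
$$\Psi(\ell)\ge v+\tfrac12\sum\vartheta_e|\ell_e|.$$

*Proof.* First let $\ell$ be as in Lemma 2, and write the root as $Z=e^{y-2i\xi}$ with $0<\xi<\pi/2$. Put
$$u_i=\xi+\tfrac i2(y-\tau_i),\qquad v_j=\tfrac\pi2-\xi+\tfrac i2(\eta_j-y).$$
Then
$$2\sin u_i=\frac{i(Z-e^{\tau_i})}{\sqrt{Ze^{\tau_i}}},\qquad2\sin v_j=\frac{Z+e^{\eta_j}}{\sqrt{Ze^{\eta_j}}}.$$

Now $\Phi$ is the real part of a holomorphic function of $\xi+iy/2$ with derivative $\sum\log2\sin v_j-\sum\log2\sin u_i$. This derivative lies in $2\pi i\mathbb Z$ by (2.1), and its imaginary part has absolute value less than $2\pi$ by (2.4). So it vanishes. By convexity and concavity, $\Psi(\ell)$ is the value of $\Phi$ at this critical point. Consequently
$$2\,\partial\Psi/\partial\ell_1=\arg\sin v_1+\arg\sin v_2-\arg\sin u_1-\arg\sin u_2 .$$
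The right side is an argument of $\mu_1$, and by (2.4) it has absolute value less than $\pi$. By Lemma 2 it equals $\operatorname{sgn}(\ell_1)\vartheta_1$. The same holds for the other edges.

So for each choice of signs, $\Psi-\operatorname{cov}$ is constant on the connected set of signed length vectors. The constant is zero, because $\Psi$ is continuous and $\Psi(0)=\Phi(0,\pi/4,0)=8\Lambda(\pi/4)$.

The tangent plane to $\Psi$ at the length vector of the given tetrahedron, taken with signs $\epsilon_e$, is therefore $v+\frac12\sum\epsilon_e\vartheta_e\ell_e$. A convex function lies above its tangent planes. Take $\epsilon_e$ to be the sign of $\ell_e$. ∎

Fix the triangulation of Lemma 1, with $E$ edges and $\nu$ tetrahedra. For $\ell\in\mathbb R^E$, let $\ell^\Delta\in\mathbb R^6$ be the induced labelling of the edges of $\Delta$. Lemmas 1 and 3 give
$$\sum_\Delta\Psi(\ell^\Delta)\ge\operatorname{Vol}(X)+\pi|\ell|.\tag{2.6}$$

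## §3 Proof of Theorem 1 (algebraic part)

From now on, statements are made for all large odd $r$, and $c$ denotes various constants independent of $r$. Edges and faces of a tetrahedron are counted with multiplicity. Put
$$q^u=e^{2\pi iu/r},\qquad\{u\}=2\sin(2\pi u/r),\qquad[u]=\{u\}/\{1\},$$
and define $\{u\}!$ and $[u]!$ as usual.

### The state sum

Removing neighborhoods of the edges from $X$ leaves a handlebody $H$. The meridians of the edges form a link $L\subset\partial H\subset DH$, framed by $\partial H$. Surgery on $L$ turns $DH$ into $M$. This is the fundamental shadow link of the triangulation [CT].

Each face gives a sphere in $DH$ which meets $L$ three times. Cutting along these spheres and capping off gives one copy of $S^3$ for each tetrahedron $\Delta$. It contains a planar tetrahedral graph $\Gamma_\Delta$.

In one triangular region of each $\Gamma_\Delta$, draw a curve $\gamma$ parallel to the boundary of the region. For each side of the region, draw a small loop around that side together with the adjacent strand of $\gamma$. Call a link $J$ *basic* if in each copy of $S^3$ it is either empty or consists of $\gamma$ and some of the three loops. There are finitely many basic links, and they lie in $DH\setminus L\subset M$.

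Give the component $L_e$ the color $2n_e$, and put $N_e=2n_e+1$. For a face $f$, let $T_f$ be the sum of its three $n_e$. The coloring is *admissible* if $2n_e\le T_f\le r-2$ whenever $e\subset f$. For a tetrahedron, let $T_1,\dots,T_4$ be the face sums and $Q_1,Q_2,Q_3$ the quadrilateral sums, and put $Q_0=r-2$. The theta and tetrahedral graphs evaluate to [MV]
$$\theta_f=(-1)^{T_f}\frac{[T_f+1]!\prod_{e\subset f}[T_f-2n_e]!}{\prod_{e\subset f}[2n_e]!},$$
$$\langle\Gamma_\Delta\rangle=\frac{\prod_{i=1}^4\prod_{j=1}^3[Q_j-T_i]!}{\prod_{e\subset\Delta}[2n_e]!}\sum_z\frac{(-1)^z[z+1]!}{\prod_{i=1}^4[z-T_i]!\prod_{j=1}^3[Q_j-z]!}.\tag{3.1}$$

The invariant of $L\cup J$ in $DH$ vanishes unless the coloring is admissible. In that case it is $\prod_f\theta_f^{-1}\prod_\Delta\langle\Gamma_\Delta\cup J\rangle$, up to a phase and a fixed power of $w_r(S^3)$.

The twelve numbers $Q_j-T_i$ with $j\ge1$ are the numbers $T_f-2n_e$. Also $(-1)^z\{z+1\}!\,\{r-2-z\}!=-\{r-1\}!$, which has modulus $r$. So we may divide by a factor independent of $n$ and $J$, and bounded above and below by powers of $r$, to obtain functions $F_J(N)$ with
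$$F_\emptyset=\Theta\prod_\Delta\sum_zt_\Delta(z),$$
where
$$\Theta=\prod_f\Big(\{r-2-T_f\}!\prod_{e\subset f}\{T_f-2n_e\}!\Big),\qquad t_\Delta(z)=\frac1{\prod_{i=1}^4\{z-T_i\}!\,\prod_{j=0}^3\{Q_j-z\}!}.$$
Here $t_\Delta(z)=0$ if one of its eight arguments is negative.

Set $F_J(N)=0$ at the other vectors of positive odd integers. Then extend $F_J$ to $(2\mathbb Z+1)^E$ so that it is odd in each variable.

For $m\in\mathbb Z^E$, let $L^*(m)$ be the skein class given by the meridians of the $L_e$, colored $m_e-1$. Negative colors are defined by the Chebyshev recursion. Such a meridian multiplies a strand colored $N_e-1$ by $(-1)^{m_e-1}[m_eN_e]/[N_e]$. Thus the surgery formula gives
$$\Big|\sum_{N\in(2\mathbb Z+1)^E}q^{m\cdot N}F_J(N)\Big|\le r^c\,|w_r(M,J\cup L^*(m))|.\tag{3.2}$$

### Difference modules

Let $k=\mathbb Q(q)$, with $q$ an indeterminate, and let $R_0=k[x_1^{\pm1},\dots,x_E^{\pm1}]$. Let $R$ be obtained from $R_0$ by inverting the elements
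$$x_e-q^j\quad\text{and}\quad x_{e}^{\pm1}x_{e'}^{\pm1}x_{e''}^{\pm1}-q^j,\tag{3.3}$$
where $j\in\mathbb Z$ and $e,e',e''$ are the edges of a face. Let $\mathbb K$ be the fraction field of $R$.

A *difference module* is an $R_0$-module with commuting $k$-linear bijections $\sigma_1,\dots,\sigma_E$ such that $\sigma_ex_{e'}=q^{2\delta_{ee'}}x_{e'}\sigma_e$. We call it *finite* if it is a finitely generated $R$-module.

**Lemma 4.** *Finite difference modules are projective over $R$. A tensor product over $R$ of semisimple finite difference modules is semisimple.*

*Proof.* The $\sigma_e$ act on distinct monomials by distinct characters. So a non-zero stable ideal of $R$ contains a monomial, and equals $R$. The Fitting ideals of a finite module are stable, so the module is projective.

Hence the finite modules form a rigid abelian tensor category. Setting every $x_e=2$ gives a fiber functor to $k$-vector spaces. So this is the category of representations of an affine group scheme over $k$ [DM]. By Chevalley's theorem [C], tensor products of semisimple representations are semisimple in characteristic zero. ∎

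Let $\mathcal F$ consist of the sequences, indexed by odd $r$, of finitely supported functions on $(2\mathbb Z+1)^E$. We identify two sequences which agree for all large $r$. This is a difference module: $q$ acts as $e^{2\pi i/r}$, $x_e$ acts as $q^{N_e}$, and $\sigma_e$ replaces $N_e$ by $N_e+2$. Let $\mathcal M\subset\mathcal F$ be the difference submodule generated by the $F_J$ with $J$ basic.

The *walls* are the hyperplanes $N_e=0$ and, for each face, $\pm N_e\pm N_{e'}\pm N_{e''}\in\{0,2r\}$. A sequence supported within a bounded distance of the walls is killed by a product of the elements (3.3). So it vanishes in $\mathcal F_R=R\otimes_{R_0}\mathcal F$. In particular, restriction to the positive orthant is a morphism of difference modules $\operatorname{pr}:\mathcal F_R\to\mathcal F_R$.

Let $N_0$ be the odd integer between $r/2$ and $r/2+2$, and put $N^0=(N_0,\dots,N_0)$. The elements (3.3) do not vanish at $N^0$. Thus elements of $\mathcal F_R$ have well defined values there.

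### The module of a tetrahedron

Fix $\Delta$, and write $t=t_\Delta$ and $Z=q^{2z}$. We regard $q^{2T_i}$ and $q^{2Q_j}$ as monomials of $R_0$, with $q^{2Q_0}=q^{-4}$. Put
$$P_a=\prod_{j=0}^3(Z-q^{2(Q_j+a)}),\qquad U_a=\prod_{i=1}^4(Z-q^{2(T_i-a)}),\qquad D_l=\prod_{a=1}^lP_aU_a .$$

The shift $z\mapsto z+1$ multiplies $t$ by $\rho=q^{-2}P_0/U_1$. Note that $\rho(\infty)=q^{-2}$ and $\rho(0)=q^2$. Raising the label $n$ of edge $1$ of $\Delta$ by one multiplies $t$ by
$$\frac{\{z-T_1\}\{z-T_2\}}{\{Q_1+1-z\}\{Q_2+1-z\}}=(\text{monomial of }R_0)\cdot\frac{(Z-q^{2T_1})(Z-q^{2T_2})}{(Z-q^{2Q_1+2})(Z-q^{2Q_2+2})}.\tag{3.4}$$
The other edges are similar. We treat $t$ as a symbol obeying these rules, and set
$$\mathcal A=\{\,p(Z)\,t/D_l\ :\ l\ge0,\ p\in R[Z],\ \deg p\le8l\,\},\qquad\mathcal A^+=Z^{-1}\mathcal A+\mathcal A+Z\mathcal A .$$

Up to a monomial, $t/D_l$ is obtained from $t$ by raising all eight arguments by $l$. A shift of $z$ or of $n$ changes these arguments by integers with sum zero. So $\mathcal A$ and $\mathcal A^+$ are stable under these shifts.

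Let $\nabla$ be the forward difference in $z$. The values of $\rho$ at $0$ and $\infty$ show that $\nabla\mathcal A^+\subset\mathcal A$. Define the difference module
$$\mathcal V_\Delta=\mathcal A/\nabla\mathcal A^+ .$$
Number the faces so that the fourth contains none of the edges adjacent to $\gamma$, and put
$$\phi_0=t,\qquad\phi_1=\frac{Z-q^{-4}}{Z-q^{2T_4-2}}\,t .$$

**Lemma 5.** *$\mathcal V_\Delta$ is finite and semisimple, and $\phi_0,\phi_1$ span $\mathbb K\otimes\mathcal V_\Delta$.*

*Proof.* For $l\ge2$ and $\deg p\le7$ we have, with some integer $j$,
$$\nabla\big(p(Z)U_l\,t/D_l\big)=\big(q^jp(q^2Z)P_l-p(Z)U_l\big)\,t/D_l .$$
Every $P_a$ is comaximal with every $U_b$ in $R[Z]$, because the elements (3.3) are invertible. By the Chinese remainder theorem, the numerator on the right takes every value modulo $P_lU_l$. So modulo $\nabla\mathcal A^+$ we may lower $l$ until $l=1$. Thus $\mathcal V_\Delta$ is finite.

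Let $\mathcal O\subset\mathbb K$ be the discrete valuation ring of $q=1$. Repeat the construction with $\mathcal O$ in place of $R$. The same argument shows that the resulting module $\mathcal V_{\mathcal O}$ is finitely generated over $\mathcal O$. Modulo $q-1$, the operator $\nabla$ is multiplication by $\rho-1$. Likewise $\sigma_1\cdots\sigma_E$ is multiplication by the product $\lambda$ of the six ratios (3.4).

Take a regular hyperideal tetrahedron with edge length $l_0$ and angle $\vartheta\ne\pi/6$. Substitute $q=1$ and $x_e=-e^{l_0}$, and replace $Z$ by $-Z$. Then $\rho=1$ becomes (2.1), and $\lambda$ becomes a real multiple of $\prod\mu_e^{-1}$. By Lemma 2 the roots of the quadratic are not real. The values of $\lambda$ at these roots are not real either, as $6\vartheta\notin\pi\mathbb Z$.

It follows that at $q=1$, over $\mathbb Q(x)$, the function $\rho-1$ has simple zeros at $0$, at $\infty$, and at the roots of an irreducible quadratic. Hence $\mathcal V_{\mathcal O}/(q-1)$ is a quadratic field extension of $\mathbb Q(x)$. It is generated by $\lambda$, so it has no proper non-zero stable subspace. The images of $\phi_0$ and $\phi_1$ form a basis of it.

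By Nakayama's lemma, $\phi_0$ and $\phi_1$ generate $\mathcal V_{\mathcal O}$. A proper non-zero stable subspace of $\mathbb K\otimes\mathcal V_\Delta$ would meet the image of $\mathcal V_{\mathcal O}$ in a saturated stable line. Its reduction modulo $q-1$ would be a stable line, which is impossible. By Lemma 4, $\mathcal V_\Delta$ has no proper non-zero submodule. ∎

Each $\sigma_e\Theta/\Theta$ is a unit of $R$, so $R\Theta$ is a difference module of rank one. Put
$$\mathcal V=R\Theta\otimes\bigotimes_\Delta\mathcal V_\Delta .$$
This is finite and semisimple by Lemmas 4 and 5.

Suppose $N$ is admissible and not near the walls. Then an element of $\mathcal A^+$, with its denominators in $R$ cleared, defines a finitely supported function of $z\in\mathbb Z$. Here $t/D_l$ is read as $t$ with raised arguments. Summation over $z$ kills $\nabla\mathcal A^+$. Multiplying these sums and extending by zero gives a morphism $\Sigma:\mathcal V\to\mathcal F_R$.

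The next lemma says that all these sums come from links.

**Lemma 6.** *There is a difference submodule $\mathcal M'\subset\mathcal M$ such that $\mathcal M'_R=R\otimes\mathcal M'$ is finite, and a morphism $s:\mathcal V\to\mathcal M'_R$ with $\operatorname{pr}\circ s=\Sigma$.*

*Proof.* Let $\mathcal W\subset\mathcal F_R$ be the sum of the modules $q^{\delta\cdot n}\Sigma(\mathcal V)$, for $\delta\in\{0,1\}^E$, and of their images under all sign changes of the $N_e$. Then $\mathcal W$ is finite and semisimple.

Fuse $\gamma$ into the three adjacent edges of $\Gamma_\Delta$. This gives eight graphs, in which the three colors are changed by $\pm1$. By [MV], their coefficients are, up to sign, ratios of products of quantum integers $[2n_e+j]$, $[T_f+j]$ and $[T_f-2n_e+j]$. The coefficient is $1$ when all three colors increase.

The summand in (3.1) for each of these graphs is $q^{\delta\cdot n}$ times an element of $\mathcal A$, for some $\delta$, up to the normalizing factor already removed. The small loop around an edge acts on the two possibilities by the scalars $-(q^{\pm1}x_e+q^{\mp1}x_e^{-1})$. Therefore some non-zero $D\in R_0$ satisfies $DF_J\in\mathcal W$ for every basic $J$.

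The two scalars are distinct. So an $R_0$-linear combination of basic links isolates a non-zero multiple of the graph in which all three colors increase. For this graph, $T_1,T_2,T_3,Q_1,Q_2,Q_3$ each increase by one. After replacing $z$ by $z+1$, its summand is $t\,\{Q_0-z\}/\{z+1-T_4\}$. Its prefactor in (3.1) is multiplied by
$$\prod_{j=1}^3[Q_j-T_4+1]\Big/\prod[2n_e+1],$$
where the last product runs over the three adjacent edges. Together these give a non-zero $\mathbb K$-multiple of $\phi_1$.

Let $\mathcal U=\mathcal M_R\cap\mathcal W$. We have shown that $\operatorname{pr}(\mathcal U)$ contains $\Sigma(D'\,\Theta\otimes\bigotimes\phi_{i_\Delta})$, with $D'\ne0$ in $R$, for each choice of indices $i_\Delta\in\{0,1\}$. By Lemma 5, the finite module $\mathcal V/\Sigma^{-1}(\operatorname{pr}\mathcal U)$ is torsion. By Lemma 4 it is zero. So $\Sigma(\mathcal V)\subset\operatorname{pr}(\mathcal U)$.

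As $\mathcal U$ is semisimple, the map $\mathcal U\to\operatorname{pr}(\mathcal U)$ splits. This gives $s$. Let $\mathcal M'$ be the preimage of $\mathcal U$ in $\mathcal M$. ∎

## §4 Proof of Theorem 1 (analytic part)

### The reciprocal of the summand

**Lemma 7.** *The factorial $\{u\}!$ extends to a nowhere vanishing holomorphic function on $0\le\operatorname{Re}u\le r/2-1$ which satisfies $\{u\}!=\{u\}\{u-1\}!$. If $u'-u$ is bounded and $0\le\operatorname{Re}u'\le r/2$, then*
$$\log|\{u\}!|=-\frac r{2\pi}\operatorname{Re}\Lambda(2\pi u'/r)+O\big(\log r+|\operatorname{Im}u|/r\big).$$

*Proof.* Let $f(u)=-\frac r{2\pi}\Lambda(2\pi u/r)$, so that $f'(u)=\log\{u\}$. Put
$$g(u)=\int_{\mathbb R}f\big(u+\tfrac12+is\big)\frac{\pi\,ds}{2\cosh^2\pi s}.$$
Integrating $f(u+v)/\sin^2\pi v$ around the strip $|\operatorname{Re}v|\le\frac12$ gives $g(u)-g(u-1)=f'(u)$. So we may define $\{u\}!=e^{g(u)-g(0)}$.

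The measure in the integral is an even probability measure. Also $f''$ is bounded, uniformly in $r$, on $\frac12\le\operatorname{Re}u\le\frac{r-1}2$. Hence $g(u)=f(u+\frac12)+O(1)$. Finally $f(\frac12)=O(\log r)$, and the integral of $|f'|$ over a segment of bounded length near $u$ is $O(\log r+|\operatorname{Im}u|/r)$. ∎

We now replace $N_e$ by a complex variable $\zeta_e=2n_e+1$, with $\operatorname{Re}\zeta_e-r/2$ bounded. We also replace $z$ by a complex variable $w$. Put
$$\ell_e=\frac{2\pi}r\operatorname{Im}\zeta_e,\qquad W=q^{2w}.$$
By Lemma 7, $1/\Theta$ is holomorphic in $\zeta$. So is $1/t_\Delta(w)$, for $w$ in the strip
$$3r/4+c\le\operatorname{Re}w\le r-c.\tag{4.1}$$
Each $x_e=q^{\zeta_e}$ has argument close to $\pi$, so the elements (3.3) have modulus at least $\frac12$. Thus each element of $R$ is holomorphic in $\zeta$ and bounded by $r^ce^{c|\ell|}$.

Let $\mathcal B_\Delta$ be obtained from $R[W^{\pm1}]$ by inverting all $P_a(W)$ and $U_a(W)$, for $a\in\mathbb Z$. Let $\mathcal N$ be the $R$-module spanned by the sequences of functions
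$$G(\zeta)=\frac1\Theta\prod_\Delta\int\frac{g_\Delta(W)}{t_\Delta(w)}\,dw,\qquad g_\Delta\in\mathcal B_\Delta .$$
Each integral is taken upward along a vertical line with $\operatorname{Re}w$ near $7r/8$. Again we identify sequences which agree for large $r$. With $\sigma_e:\zeta_e\mapsto\zeta_e+2$, this is a difference module.

**Lemma 8.** *These integrals converge. For each $G\in\mathcal N$ there is a constant $c$ such that, when all $|\operatorname{Re}\zeta_e-r/2|\le2$,*
$$|G(\zeta)|\le r^c\exp\Big(-\frac r{2\pi}\operatorname{Vol}(X)-\Big(\frac r2-c\Big)|\ell|\Big).$$

*Proof.* Every argument in $\Theta$ has real part $r/4+O(1)$, and $h(\pi/2,s)=0$. So $|1/\Theta|\le r^ce^{c|\ell|}$.

Choose the constant in (4.1) so large that the poles of $g_\Delta$ are at distance at least $1$ from the strip. On the strip write
$$\frac{2\pi w}r=\frac{3\pi}2+\xi+\frac{iy}2+O(1/r),\qquad0\le\xi\le\frac\pi2 .$$
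Lemma 7 gives
$$|g_\Delta(W)/t_\Delta(w)|\le r^ce^{c(|\ell|+|y|)}\exp\Big(-\frac r{2\pi}\Phi(\ell^\Delta,\xi,y)\Big).$$
By (2.5) the integral converges, and its contour may be moved anywhere in the strip.

Choose $\xi$ so that $\min_y\Phi=\Psi(\ell^\Delta)$. For any fixed $c'>0$,
$$\frac r{2\pi}\Phi\ge\Big(\frac r{2\pi}-c'\Big)\Psi(\ell^\Delta)+c'(\pi|y|-c|\ell|).$$
Taking $c'$ large and using (2.5) again, we see that the integral is at most $r^ce^{c|\ell|}\exp(-\frac r{2\pi}\Psi(\ell^\Delta))$. Multiply over $\Delta$ and apply (2.6). ∎

### The bilinear identity

**Lemma 9.** *There is an element $\Omega=\sum G_i\otimes v_i$ of $\mathcal N\otimes_R\mathcal V$ which is fixed by every $\sigma_e$, and which satisfies*
$$\sum_iG_i(N^0)\,\Sigma(v_i)(N^0)=(r/2)^\nu .$$

*Proof.* For one tetrahedron consider the kernel
$$\kappa=\frac W{W-Z}\cdot\frac{t(z)}{t(w)},$$
where both copies of $t$ have the same $n$. Let $\sigma_0$ be the simultaneous shift of $z$ and $w$ by one.

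Let $\sigma$ be any of $\sigma_0,\dots,\sigma_E$, and write $\sigma t=\lambda t$. Then
$$(\sigma-1)\kappa=\frac W{\lambda(W)}\cdot\frac{\lambda(Z)-\lambda(W)}{W-Z}\cdot\frac{t(z)}{t(w)}.$$
Since $\lambda t\in\mathcal A$, this lies in $\mathcal E=\mathcal B_\Delta t(w)^{-1}\otimes_R\mathcal A$.

Put $\omega_\Delta=(\sigma_0-1)\kappa$. Then
$$(\sigma_e-1)\omega_\Delta=(\sigma_0-1)(\sigma_e-1)\kappa\in(\sigma_0-1)\mathcal E .$$
Integrating over $w$ and passing from $\mathcal A$ to $\mathcal V_\Delta$ kills $(\sigma_0-1)\mathcal E$. So the image of $\omega_\Delta$ is fixed by the $\sigma_e$. Let $\Omega$ be the product of these images and $\Theta^{-1}\otimes\Theta$.

Now evaluate at $N^0$, using a line $\operatorname{Re}w=b\notin\frac12\mathbb Z$ with $b$ near $7r/8$. Reindexing the sum gives
$$\sum_z\int\omega_\Delta\,dw=\sum_z\Big(\int_{\operatorname{Re}w=b+1}-\int_{\operatorname{Re}w=b}\Big)\kappa\,dw .$$
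The poles of $\kappa$ lie at $w\in z+\frac r2\mathbb Z$, and $t(z)$ is supported in $3r/4-c\le z\le r$. So there is just one pole between the two lines. It occurs when $w=z$ is the integer in $(b,b+1)$, and its residue is $r/4\pi i$. Thus each tetrahedron contributes $r/2$. ∎

We now convert this identity at the single coloring $N^0$ into an identity for the full sums and integrals.

Let $\mathcal H=\mathcal N\otimes_k\mathcal M'$. Its elements define functions $H(\zeta,N)$ for large $r$. It carries the commuting operators
$$a_e=1-q^{N_e-\zeta_e},\qquad b_e=\sigma_e\otimes\sigma_e-1 .$$
The Koszul homology of $a_1,\dots,a_E$ on $\mathcal H$ is
$$\operatorname{Tor}^{R_0}_*(\mathcal N,\mathcal M')=\operatorname{Tor}^R_*(\mathcal N,\mathcal M'_R).$$
In degree zero this is $\mathcal N\otimes_R\mathcal M'_R$. In positive degrees it vanishes, because $\mathcal M'_R$ is projective.

Let $C_0\in\mathcal H$ represent $(1\otimes s)\Omega$. By Lemmas 6 and 9,
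$$C_0(N^0,N^0)=(r/2)^\nu .\tag{4.2}$$

Tensor $\mathcal H$ with the exterior algebra on symbols $\alpha_e,\beta_e$, and put
$$d'=\sum_ea_e\frac\partial{\partial\alpha_e},\qquad d''=\sum_eb_e\,\beta_e\wedge .$$
These are anticommuting differentials. As $\Omega$ is fixed by the $\sigma_e$, we have $d''C_0=d'C_1$ for some $C_1$. Exactness in positive degrees then gives, inductively, elements
$$C_p=\sum_{|I|=|I'|=p}H_{I,I'}\,\alpha_I\beta_{I'}\quad\text{with}\quad d''C_p=d'C_{p+1}.\tag{4.3}$$

Only finitely many elements of $\mathcal N$ occur in the $C_p$. Fix an integer $m\ge c+1$, where $c$ serves in Lemma 8 for all of them. Put
$$\chi_e=\tfrac12\big(1+e^{\pi i(\zeta_e-N_e)}\big)\,q^{m(N_e-\zeta_e)}.$$
This is invariant under $\sigma_e\otimes\sigma_e$, and $|\chi_e|\le e^{(r/2-m)|\ell_e|}$. Define two operations on the pair of variables $(\zeta_e,N_e)$:
$$\operatorname{int}_eH=\frac1r\sum_{N_e}\int_{\operatorname{Re}\zeta_e=r/2}\chi_eH\,d\zeta_e,\qquad\operatorname{ev}_eH=H|_{\zeta_e=N_e=N_0}.$$
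By Lemma 8, all the integrals below converge absolutely, and their contours may be shifted by $2$. So $\operatorname{int}_e$ kills each $b_eH_{I,I'}$. Clearly $\operatorname{ev}_e$ kills each $a_eH_{I,I'}$.

Suppose that $b_eH=a_eH'$, for functions of $(\zeta_e,N_e)$ obtained from the $H_{I,I'}$ by applying these operations in the other variables. Then $\chi_eH'=b_e(\chi_eH/a_e)$. So $\operatorname{int}_eH'$ is $2\pi i/r$ times the sum of the residues of $\chi_eH/a_e$ in $r/2<\operatorname{Re}\zeta_e<r/2+2$.

As $r$ is odd, $\chi_e/a_e$ has poles only at $\zeta_e\in N_e+2r\mathbb Z$, each with residue $r/2\pi i$. Also $H$ is supported in $|N_e|\le r+c$. So the only pole which contributes is at $\zeta_e=N_e=N_0$, and
$$\operatorname{int}_eH'=\operatorname{ev}_eH.\tag{4.4}$$

Write $H_p=H_{I,I}$ for $I=\{1,\dots,p\}$, and let $e=p+1$. The coefficient of $\alpha_I\beta_{I\cup\{e\}}$ in (4.3) says that $b_eH_p=\pm a_eH_{p+1}$, up to terms $b_iH_{*,*}$ with $i<e$ and terms $a_jH_{*,*}$ with $j>e$. Apply $\operatorname{int}_i$ for $i<e$ and $\operatorname{ev}_j$ for $j>e$. This removes those terms. By (4.4), the number
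$$\operatorname{int}_1\cdots\operatorname{int}_p\operatorname{ev}_{p+1}\cdots\operatorname{ev}_EH_p$$
is independent of $p$, up to sign.

Write $H_E=\sum_iG_i\otimes f_i$ with $G_i\in\mathcal N$ and $f_i\in\mathcal M$. Compare $p=0$ with $p=E$. Using (4.2) and the fact that each $N_e$ is odd, we obtain
$$\sum_i\Big(\int G_i(\zeta)\prod_e\frac{1-e^{\pi i\zeta_e}}{2r}\,q^{-m\zeta_e}\,d\zeta\Big)\Big(\sum_Nq^{m(N_1+\dots+N_E)}f_i(N)\Big)=\pm\Big(\frac r2\Big)^\nu .\tag{4.5}$$

By Lemma 8, each integral in (4.5) is at most $r^ce^{-r\operatorname{Vol}(X)/2\pi}$ in modulus. So one of the sums over $N$ is at least $r^{-c}e^{r\operatorname{Vol}(X)/2\pi}$ in modulus.

Each $f_i$ is a fixed $k$-linear combination of shifts of the $F_J$, multiplied by monomials. A fixed rational function of $q$ is $O(r^c)$. By (3.2), each sum over $N$ is therefore at most $r^c$ times the largest of the invariants of finitely many fixed skein classes $J\cup L^*(m')$. These classes are $\mathbb Q(A)$-linear combinations of $J_1,\dots,J_d$. This proves Theorem 1. ∎

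## §5 Proof of Theorem 2

The double $M$ is obtained from $Y\#\overline Y$ by surgery on $K\#\overline K$. Let $J$ be one of the links of Theorem 1. The sphere of the connected sum meets $K\#\overline K$ in two points, and meets $J$ in some even number $2p$ of points.

Color $K\#\overline K$ by an even color $a$. The TQFT space of the sphere has an orthogonal basis indexed by the paths
$$\mathbf a=(a=a_0,a_1,\dots,a_{2p}=a),\qquad a_{i+1}=a_i\pm1,\quad0\le a_i\le r-2 .$$
The self-pairing of a basis vector is a ratio of products of a bounded number of non-zero quantum integers. Each of these has modulus between $\frac12$ and $r$. The surgery and gluing formulas give
$$|w_r(M,J)|\le r^c\max_{\mathbf a}|\lambda_{\mathbf a}|\,|\lambda'_{\mathbf a}|.\tag{5.1}$$
Here $\lambda_{\mathbf a}$ is the invariant of $Y$ obtained by closing up the part of $K\cup J$ on one side of the sphere with the basis vector $\mathbf a$. The number $\lambda'_{\mathbf a}$ is defined in the same way from the mirror image of the other side.

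We now replace the basis vector by links. Repeatedly cancelling adjacent opposite steps of $\mathbf a$ gives a crossingless matching of the $2p$ points. Let $v$ be the vector given by this matching together with a single strand colored $a$. The pairing of $v$ with $\mathbf a$ is $[a+1]$ times $p$ bubble coefficients. Each of these is, up to sign, a ratio of non-zero quantum integers.

The projection onto $\mathbf a$ is a product of $2p$ operators. The $i$-th is a linear polynomial in the loop which surrounds one end of the strand colored $a$ and the first $i$ points. It selects $a_i$ from the two values $a_{i-1}\pm1$. Its denominator is the difference $\pm\{1\}\{a_{i-1}+1\}\ne0$ of the two eigenvalues of that loop.

Applying this projection to $v$ expresses $\lambda_{\mathbf a}$ as a linear combination, with coefficients $O(r^c)$, of numbers $w_r(Y,K_a\cup J')$. Each link $J'\subset X$ is obtained from $J\cap X$ by adding a crossingless matching and some of the $2p$ loops. These links form a finite set independent of $r$ and $a$. The same applies to $\lambda'_{\mathbf a}$.

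So (5.1) gives $|w_r(M,J)|\le r^c\max_{J'}\|X,J'\|_r^2$. Theorem 2 now follows from Theorem 1. ∎

## §6 Proof of Theorem 3

A simple closed curve on $\partial X$ acts on the TQFT space of the torus with operator norm at most $2$, since it is diagonal in a suitable orthonormal basis. By hypothesis, each link $J_i$ of Theorem 2 is a $\mathbb Q(A)$-linear combination of multicurves on $\partial X$. Hence
$$\|X,J_i\|_r\le r^c\|X,\emptyset\|_r ,$$
and the inequality follows from Theorem 2.

Now let $X$ be the exterior of a hyperbolic two-bridge knot whose non-abelian characters form an irreducible curve. Let $x$ be the meridian. Let $\mathcal Q$ be the quotient of the skein module of $X$ over $\mathbb C[A^{\pm1}]$ by the span of the links in a collar of $\partial X$. We must show that $\mathcal Q\otimes\mathbb C(A)=0$.

By Lê [L], the skein module is finitely generated over $\mathbb C[A^{\pm1}][x]$. At $A=-1$ it is the character ring of $X$, which is reduced for two-bridge knots [PS, LT].

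The character variety has two components, the abelian one and the one containing the hyperbolic holonomy. The function $x$ is non-constant on both. Each maps birationally onto its image in the character variety of $\partial X$. This is clear for the first, and is Dunfield's theorem [D] for the second. The two images differ, because the trace of the longitude is constant only on the first.

So the traces of boundary curves generate the character ring after tensoring over $\mathbb C[x]$ with $\mathbb C(x)$. This step follows Lê and Tran [LT]. By Nakayama's lemma, $\mathcal Q$ is a finitely generated torsion module over $\mathbb C[A^{\pm1}][x]$. Thus $\mathcal Q\otimes\mathbb C(A)$ is finite dimensional over $\mathbb C(A)$.

It is also a module over the skein algebra of the torus. That algebra is the fixed ring of an outer involution of the generic quantum torus [FG]. So it is simple [M] and infinite dimensional, and it has no non-zero finite dimensional module. Hence $\mathcal Q\otimes\mathbb C(A)=0$. ∎
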